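\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\bE{\mathbf E}\def\1{\mathbf 1}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cR{\mathcal R}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\op{\mathrm{op}}\def\tr{\operatorname{tr}}\def\eps{\varepsilon}

\begin{document}
\title{The large deviation principle for high-dimensional random geometric
graphs and for dynamical systems on them}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
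We prove the large deviation principle (LDP) in the cut metric for dense random
geometric graphs on $n$ vertices whose dimension $d$ tends to infinity at an
arbitrary rate. The result covers spheres, Gaussian space, Hamming spaces, tori,
and a general class of product geometries. The Chatterjee--Varadhan LDP for
Erd\H{o}s--R\'enyi graphs remains valid exactly when $d\gg n^2$. For
$d\asymp n^2$ the rate function contains a regularized Fredholm determinant. For
$1\ll d\ll n^2$ the scaling sequence drops from $n^2$ to $n\sqrt d$, and on the
sphere the rate function is the trace of an explicit kernel. We deduce the LDP
for interacting dynamical systems on these graphs.
\end{abstract}

\section{Introduction}\label{sec.intro}

A large network of interacting units is usually studied through its continuum
limit, in which the random graph is replaced by a deterministic kernel
\cite{Med}. Large deviation theory measures how reliable this replacement is.
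For graphs with independent edges the answer is known. Chatterjee and Varadhan
\cite{CV} proved the LDP for Erd\H{o}s--R\'enyi graphs in the cut metric, and
Dupuis and Medvedev \cite{DM} extended it to inhomogeneous graphs and to the
dynamics on them. The probability of a macroscopic deviation is exponentially
small in $n^2$. In many networks, however, two units are linked because they are
similar across a long list of features, and then the edges are dependent. This
paper determines the large deviations of such networks.

We consider the system
\begin{equation}\label{KM}
\dot u^n_i=f(u^n_i,t)+\frac1n\sum_{j=1}^nX_{ij}D(u^n_i,u^n_j),\qquad
u^n_i(0)=g(i/n),\quad i\in[n].
\end{equation}
The choice $D(u,v)=\sin(v-u)$ gives the Kuramoto model. Vertex $i$ carries
$d=d(n)$ features $\xi_i^1,\dots,\xi_i^d$, and all features are independent with
a common law $\mu$. A centered symmetric kernel $h$ defines the similarity
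\begin{equation}\label{Z}
Z_{ij}=\frac1{\sqrt d}\sum_{\ell=1}^dh(\xi_i^\ell,\xi_j^\ell),\qquad i\ne j,
\end{equation}
and the adjacency matrix is
\begin{equation}\label{X}
X_{ij}=\1\{U_{ij}\le W(i/n,j/n,Z_{ij})\},\qquad X_{ii}=0.
\end{equation}
The variables $U_{ij}=U_{ji}$ are uniform on $[0,1]$, independent of each other
and of the features.

\begin{ex}\label{ex.threshold}
Let $\Phi$ be the standard normal distribution function, $p\in(0,1)$, and
$z_p=\Phi^{-1}(p)$. For $W(x,y,z)=\1\{z\ge-z_p\}$ we call \eqref{X} the
\emph{threshold graph}. With $h(\xi,\xi')=\xi\xi'$ and Gaussian or $\pm1$
features, it is the random geometric graph of asymptotic density $p$ in Gaussian
space or on the hypercube. Normalizing the Gaussian vectors to length $\sqrt d$
gives the spherical random geometric graph.
\end{ex}

As soon as $d\to\infty$, the threshold graph converges to the constant graphon
$p$, so the continuum limit does not detect the geometry. The large deviations
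do. On the sphere, in Gaussian space, and on the hypercube, our main theorem
gives the following exponents for the probability that the graph is close to a
graphon $V$.
\begin{enumerate}
\item If $d\gg n^2$, the exponent is that of Chatterjee and Varadhan.
\item If $n/\sqrt d\to\theta\in(0,\infty)$, it is
\[
n^2\inf_m\Big\{\frac12\iint\kappa(V,m)-\frac1{2\theta^2}\log{\det}_2(1+\theta m)\Big\}.
\]
The kernel $m$ is a collective shift of the similarities, $\kappa$ is an explicit
entropy cost for a single edge, and $\det_2$ is the Carleman--Fredholm
determinant.
\item If $1\ll d\ll n^2$, it is
\[
\tfrac12\,n\sqrt d\;\tr\big(\Phi^{-1}(V)-\Phi^{-1}(p)\big),
\]
where $\Phi^{-1}$ is applied pointwise. The rate is infinite unless this kernel is
positive semidefinite.
\end{enumerate}
Thus, for $d\ll n^2$, every graphon is approximated with probability
$e^{-o(n^2)}$, and so is every motion that a graphon can produce in \eqref{KM}.
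Theorem~\ref{thm.main} gives all three rate functions for general $\mu$, $h$, and
$W$.

In general $Z$ has no explicit density, and for $d<n$ even a Gaussian Gram matrix
is singular. We therefore reveal the features one after another and regard $Z$ as
the endpoint of a random walk. Conditioning on a rare event for the graph leaves
the features exchangeable, so the entries of the conditioned walk are
asymptotically Brownian bridges. Testing these bridges with exponential
martingales splits the cost of the event in two. One part is the entropy of
individual edges, and the other is determined by the partition function of a
single feature. This argument treats the three regimes together.

Our results belong to two lines of research. The first is the theory of large
deviations for graphons. Besides \cite{CV,DM}, it covers block models and other
graphs with independent edges \cite{BCGPS,Mar}, graphs with given degrees
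\cite{DS}, and edges that evolve in time \cite{BBR}. Samples from a fixed graphon,
which include dense geometric graphs of fixed dimension, are studied in \cite{GP}.
For the edge count of geometric graphs in fixed dimension, see \cite{CH}. The
second line concerns geometry in high dimension. Bubeck, Ding, Eldan, and R\'acz
\cite{BDER} proved that the dense spherical graph is close to the
Erd\H{o}s--R\'enyi graph in total variation exactly when $d\gg n^3$; see
\cite{BG,BB,HMS2,DMSWX} for other features, geometries, and densities. The scale
$d\asymp n^2$ appears in the Ramsey lower bound of Ma, Shen, and Xie \cite{MSX} and
in its refinements \cite{HMS1,LN}. These papers estimate the probabilities of the
complete and the empty graph when $n/\sqrt d$ is small. We know of no earlier LDP
for the graphon of a geometric graph of growing dimension.

Several ideas used below are taken from earlier work. The passage from graphs to
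dynamics by contraction is due to \cite{DM}. Graphons with values in probability
measures come from \cite{LS,ADW}. The representation of relative entropy as the
energy of a drift is due to F\"ollmer \cite{Fol}; see also \cite{BD,Leh}.
Lemma~\ref{lem.one} is a Laplace approximation in the spirit of \cite{Bol}. The
dependence of the rate on the sub-Gaussian constant of the features
(Corollary~\ref{cor.explicit}) has a counterpart for the top eigenvalue of Wigner
matrices \cite{GH,AGH}.

Section~\ref{sec.model} lists the assumptions, and Section~\ref{sec.graphon}
prepares the tools from graph limit theory. The LDPs are stated in
Section~\ref{sec.ldp}. They are proved for graphs in Section~\ref{sec.proof} and
for dynamics in Section~\ref{sec.contract}. Section~\ref{sec.ext} treats the sphere
and derives the consequences for threshold graphs. Lower semicontinuity of the
rate function is shown in the appendix.

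\section{The model}\label{sec.model}

Let $\mu$ be a probability measure on a Polish space.

\begin{assume}\label{as.h}
The kernel is a finite or infinite sum
$h(\xi,\xi')=\sum_r\lambda_r\phi_r(\xi)\phi_r(\xi')$, where the $\phi_r$ are
centered and orthonormal in $L^2(\mu)$, $\lambda_r\ne0$, and
$\sum_r\lambda_r^2=1$. One of the following holds.
\begin{enumerate}
\item \emph{The bounded case}: $\sum_r|\lambda_r|L_r^2<\infty$, where
$L_r=\sup|\phi_r|$.
\item \emph{The Gaussian case}: $\mu=N(0,1)$ and $h(\xi,\xi')=\xi\xi'$. We then
put $L_1=1$.
\end{enumerate}
\end{assume}

\begin{ex}\label{ex.geom}
The bounded case includes inner products of vectors with independent bounded
standardized coordinates. After centering and scaling, it includes the Hamming
distance between uniform words over a finite alphabet. It also includes the
$\ell^q$ distance on the torus, $1\le q<\infty$, because the Fourier coefficients
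of $|x|^q$ on the circle are $O(k^{-2})$.
\end{ex}

The function $W:[0,1]^2\times\R\to[0,1]$ is Borel, symmetric in its first two
arguments, and continuous almost everywhere (a.e.). About the dimension we assume
only that
\[
d\to\infty,\qquad \theta_n:=n/\sqrt d\to\theta\in[0,\infty].
\]
The scaling sequence is
\[
a_n=n^2\quad\text{if }\theta<\infty,\qquad a_n=n\sqrt d\quad\text{if }\theta=\infty.
\]
In all cases $a_n\asymp n\min(n,\sqrt d)$, and therefore $n\ll a_n\ll nd$.

In \eqref{KM}, the function $g$ is continuous, $D$ is bounded and Lipschitz, and
$f$ is bounded, continuous, and Lipschitz in $u$ uniformly in $t$. The time
interval $[0,T]$ is fixed.

We write $R(\cdot\|\cdot)$ for relative entropy, $\gamma_m$ for $N(m,1)$, and $G$
for a standard normal variable. The constants $c,C>0$ do not depend on $n$ and may
change from line to line.

\section{The space of graphons}\label{sec.graphon}

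Let $\cH$ be the Hilbert space of symmetric kernels in $L^2([0,1]^2)$. Its
elements act as integral operators on $L^2([0,1])$, and $\preceq$ denotes the
operator order. We have
\[
\|A\|_\square:=\sup_{S,S'}\Big|\int_{S\times S'}A\Big|\le\|A\|_\op\le\|A\|_2 .
\]
An \emph{array} is a symmetric $n\times n$ matrix $Y$ with zero diagonal. We
identify it with the kernel $Y(x,y)=Y_{\lceil nx\rceil\lceil ny\rceil}$. A
\emph{step function} is one that is constant on the cells of a dyadic partition. A
step kernel is turned into an array by evaluation at $(i/n,j/n)$, $i\ne j$.

Let $\cX$ be the set of pairs $(V,\sigma)$, where $V\in\cH$, $0\le V\le1$, and
$\sigma:[0,1]\to[0,1]$ is measure preserving. The map $\sigma$ records the
positions of the vertices. It need not be injective, since vertices at the same
position may behave differently. Put
\[
\delta\big((V,\sigma),(V',\sigma')\big)=\inf_\varrho\big\{
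\|V(\varrho\,\cdot,\varrho\,\cdot)-V'\|_\square+\|\sigma\circ\varrho-\sigma'\|_1\big\},
\]
where $\varrho$ ranges over measure preserving bijections. Identifying pairs at
distance zero gives a metric space $\hat\cX$. It is a closed subset of the space
of graphon-signals, which is compact \cite[Theorem~3.6]{Lev}. The random graph is
represented by the class $\hat H^n$ of $(X,\mathrm{id})$. For a permutation $\pi$
of $[n]$, write
\[
Y^\pi_{ij}=Y_{\pi(i)\pi(j)},\qquad \sigma_\pi(x)=\pi(\lceil nx\rceil)/n .
\]
The pair $(X^\pi,\sigma_\pi)$ is within $1/n$ of a rearrangement of
$(X,\mathrm{id})$.

To describe limits of similarities we use \emph{probability graphons}. These are
symmetric measurable families $\nu=(\nu_{xy})$ of probability measures on $\R^j$.
Integration against $dx\,dy\,\nu_{xy}$ is denoted by $\bE$. Let $Y^n$ be random
$\R^j$-valued arrays, and let $x_1,\dots,x_4$ be independent uniform points of
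$[0,1]$, independent of $Y^n$. We write $Y^n\Rightarrow\nu$ if
\begin{equation}\label{four}
\big((x_a)_{a\le4},(Y^n(x_a,x_b))_{a<b}\big)\longrightarrow
\big((x_a)_{a\le4},(Y_{ab})_{a<b}\big)\quad\text{in law},
\end{equation}
where, given the points, the $Y_{ab}$ are independent with laws $\nu_{x_ax_b}$.

\begin{lem}\label{lem.op}
Let $Y^n\Rightarrow\nu$. Let $\sigma^n:[0,1]\to[0,1]$ be random maps that converge
in $L^1$, in probability, to a deterministic map $\sigma$. Let $\psi$ be bounded,
Borel, symmetric in its first two arguments, and a.e.\ continuous for the law of
$(\sigma(x_1),\sigma(x_2),Y_{12})$. Then the kernels
$\psi(\sigma^n(x),\sigma^n(y),Y^n(x,y))$ converge in operator norm, in probability,
to $\bar\psi(x,y)=\int\psi(\sigma(x),\sigma(y),\cdot)\,d\nu_{xy}$.
\end{lem}

\begin{proof}
The law of $(x_a)$ does not depend on $n$. By Lusin's theorem, we may therefore
adjoin $\sigma(x_a)$ and $\bar\psi(x_a,x_b)$ to both sides of \eqref{four}. On the
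left we may then replace $\sigma(x_a)$ by $\sigma^n(x_a)$. Let $\Delta$ be the
difference of the two kernels in the statement. By the continuous mapping theorem,
\[
\E\tr\Delta^4=\E\,\Delta(x_1,x_2)\Delta(x_2,x_3)\Delta(x_3,x_4)\Delta(x_4,x_1)
\]
converges to the mean of a product of four conditionally independent centered
variables. This mean is zero, and $\|\Delta\|_\op^4\le\tr\Delta^4$.
\end{proof}

The next lemma is a form of the compactness argument of Lov\'asz and Szegedy.

\begin{lem}\label{lem.compact}
Let $Y^n$ be random $\R^2$-valued arrays with $\|Y^n\|_2\le C$. Along a
subsequence, there are events of probability at least $1/n$ and permutations
$\pi$, both determined by $Y^n$, with the following property. Conditionally on
these events, $(Y^n)^\pi\Rightarrow\nu$ and $\sigma_\pi\to\sigma$ in $L^1$. Here
$\nu$ and $\sigma$ are deterministic, $\nu$ has finite second moment under $\bE$,
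and $\sigma$ is measure preserving.
\end{lem}

\begin{proof}
Let $\{\psi_j\}$ be a countable dense subset of $C_0(\R^2)$ that is closed under
rational linear combinations. The weak regularity lemma \cite[Chapter~9]{Lov}
gives nested partitions $\mathcal P_1,\mathcal P_2,\dots$ of $[n]$ with three
properties. Each class of $\mathcal P_k$ is split into a number of possibly empty
classes that depends only on $k$. For $j\le k$, the kernel $\psi_j(Y^n)$ is within
$1/k$ in cut norm of its block average over $\mathcal P_k$. The position $i/n$
varies by at most $1/k$ on each class of $\mathcal P_k$. Let $\pi$ order the
vertices so that all classes become consecutive intervals in lexicographic order.

List the relative sizes of all classes, the block averages of all $\psi_j(Y^n)$,
and the class averages of $i/n$. The list is a random point in a fixed countable
product of compact intervals. Pass to a subsequence along which its law converges,
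and fix a point $\mathbf p$ in the support of the limit. Our events say that the
list lies in a neighborhood of $\mathbf p$. We let the neighborhood shrink so
slowly that the events have probability at least $1/n$.

The piecewise constant functions encoded by $\mathbf p$ form bounded martingales
in $k$. Call their limits $V_j$ and $\sigma$. By the triangle inequality,
uniformly on our events,
\[
\|\psi_j((Y^n)^\pi)-V_j\|_\square\to0,\qquad\|\sigma_\pi-\sigma\|_1\to0 .
\]
For a.e.\ $(x,y)$, the map $\psi_j\mapsto V_j(x,y)$ extends to a positive linear
functional, that is, to a measure $\nu_{xy}$. The bound $\|Y^n\|_2\le C$ shows that
these measures have mass one and that the second moment is finite. The counting
lemma \cite[Chapter~10]{Lov} now gives \eqref{four}.
\end{proof}

\section{The LDPs}\label{sec.ldp}

We first define the cost of shifting the mean of $Z$ by a kernel $m$. A
\emph{profile} is a step function $x\mapsto\rho_x$ with values in the probability
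measures on the feature space, such that
$\cR(\rho):=\int R(\rho_x\|\mu)\,dx<\infty$. Put
\[
\bar\phi_r(x)=\int\phi_r\,d\rho_x,\qquad
m_\rho(x,y)=\iint h\,d\rho_x\,d\rho_y=\sum_r\lambda_r\bar\phi_r(x)\bar\phi_r(y),
\]
and define the closed convex set
\[
\cA=\big\{A\in\cH:\ \tfrac12\langle A,m_\rho\rangle\le\cR(\rho)
\text{ for every profile }\rho\big\}.
\]
Pinsker's inequality, or its Gaussian analogue, gives
\begin{equation}\label{pinsker}
\|\bar\phi_r\|_2^2\le2L_r^2\,\cR(\rho).
\end{equation}
For a step function $v$ and small $\eps$, take $\rho_x=(1+\eps v(x)\phi_r)\mu$ in
the bounded case and $\rho_x=\gamma_{\eps v(x)}$ in the Gaussian case. Then
\begin{equation}\label{small}
m_\rho=\eps^2\lambda_r\,v\otimes v,\qquad
\cR(\rho)=\tfrac12\eps^2\|v\|_2^2+o(\eps^2).
\end{equation}
It follows from \eqref{pinsker} and \eqref{small} that
\begin{equation}\label{sandwich}
\{A:\|A\|_\op\le c\}\subset\cA\subset\{A:\lambda_rA\preceq1\text{ for all }r\}.
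\end{equation}
Hence the interior $\cA^\circ=\bigcup_{0<t<1}t\cA$ is also open for the operator
norm. For $A\in\cA^\circ$ let
\[
\Lambda(A)=-\tfrac12\log{\det}_2(1-A\otimes h)=\tr\varphi(A),\qquad
\varphi(\alpha)=-\tfrac12\sum_r\big[\log(1-\lambda_r\alpha)+\lambda_r\alpha\big].
\]
The function $\varphi$ is convex,
$\varphi(\alpha)=\alpha^2/4+O(|\alpha|^3)$, and
$\varphi(\alpha)\ge c\min(\alpha^2,|\alpha|)$. So $\Lambda$ is convex and
nonnegative, and it tends to infinity with $\|A\|_2$. It is continuously
differentiable on $\cA^\circ$, with gradient $\varphi'(A)$. The cost of the shift
$m\in\cH$ is
\begin{equation}\label{K}
K_\theta(m)=\begin{cases}
\frac14\|m\|_2^2,&\theta=0,\\[2pt]
\sup_{A\in\cA^\circ}\big\{\frac1{2\theta}\langle A,m\rangle-\frac1{\theta^2}\Lambda(A)\big\},
&0<\theta<\infty,\\[2pt]
\sup_{A\in\cA}\frac12\langle A,m\rangle,&\theta=\infty.
\end{cases}
\end{equation}

Next we define the cost of a single edge. For $m\in\R$ and $v\in[0,1]$, put
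\begin{align*}
\bar W(x,y,m)&=\E\,W(x,y,m+G),\\
\kappa(x,y;v,m)&=\sup_{s,t\in\R}\Big\{sv-\log\E\big[e^{tG}
\big(1+(e^s-1)W(x,y,m+G)\big)\big]\Big\}.
\end{align*}
Thus $\kappa$ is the least entropy needed to give an edge probability $v$ while its
similarity keeps the mean $m$. Let $R(v\|v')$ denote the relative entropy of two
Bernoulli laws. For $(V,\sigma)\in\cX$ and $0<\theta<\infty$ define
\begin{align*}
\Upsilon_0(V,\sigma)&=\frac12\iint R\big(V(x,y)\,\|\,\bar W(\sigma(x),\sigma(y),0)\big)\,dx\,dy,\\
\Upsilon_\theta(V,\sigma)&=\inf_{m\in\cH}\Big\{\frac12\iint
\kappa\big(\sigma(x),\sigma(y);V(x,y),m(x,y)\big)\,dx\,dy+K_\theta(m)\Big\},\\
\Upsilon_\infty(V,\sigma)&=\inf\big\{K_\infty(m):\ m\in\cH,\
V(x,y)=\bar W(\sigma(x),\sigma(y),m(x,y))\text{ a.e.}\big\}.
\end{align*}
Finally, for $\hat V\in\hat\cX$ and $\theta\in[0,\infty]$, let
$I_\theta(\hat V)=\inf\{\Upsilon_\theta(V,\sigma):(V,\sigma)\in\hat V\}$.

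\begin{thm}\label{thm.main}
Under the assumptions of Section~\ref{sec.model}, $\{\hat H^n\}$ satisfies the LDP
on $\hat\cX$ with scaling sequence $a_n$ and rate function $I_\theta$. That is, the
level sets of $I_\theta$ are compact, and for all open $\mathcal O$ and closed
$\mathcal C$,
\[
\liminf_{n\to\infty}\frac1{a_n}\log\P(\hat H^n\in\mathcal O)\ge-\inf_{\mathcal O}I_\theta,
\qquad
\limsup_{n\to\infty}\frac1{a_n}\log\P(\hat H^n\in\mathcal C)\le-\inf_{\mathcal C}I_\theta.
\]
\end{thm}

\begin{rem}
Forgetting $\sigma$ is a continuous map, so the theorem gives an LDP on the usual
space of unlabeled graphons. If $W$ does not depend on $z$, then
$\kappa=R(v\|W(x,y))$. For $\theta<\infty$ we recover the undirected form of
\cite[Theorem~4.1]{DM} for a.e.\ continuous $W$.
\end{rem}

We turn to the dynamics. For $(V,\sigma)\in\cX$, let $u=F(V,\sigma)$ be the unique
solution in $\cY=C([0,T],L^2([0,1]))$ of
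\begin{equation}\label{cKM}
\partial_tu(t,x)=f(u(t,x),t)+\int V(x,y)D(u(t,x),u(t,y))\,dy,\qquad
u(0,x)=g(\sigma(x)).
\end{equation}
Let $\hat\cY$ be the metric quotient of $\cY$ under the pseudometric
$\inf_\varrho\|u(\cdot,\varrho\,\cdot)-v\|_\cY$. The solution of \eqref{KM} is
represented by the class $\hat u^n$ of $u^n(t,x)=u^n_{\lceil nx\rceil}(t)$.

\begin{lem}\label{lem.cont}
$F$ induces a continuous map $\hat\cX\to\hat\cY$.
\end{lem}

\begin{thm}\label{thm.dyn}
The sequence $\{\hat u^n\}$ satisfies the LDP on $\hat\cY$ with scaling sequence
$a_n$ and rate function
$J_\theta(\hat u)=\inf\{I_\theta(\hat V):F(\hat V)=\hat u\}$.
\end{thm}

\section{The proof of Theorem~\ref{thm.main}}\label{sec.proof}

\subsection{Reduction to the array of similarities}\label{sec.reduce}

Let $\nu$ be a probability graphon on $\R\times[0,1]$, with coordinates $(z,w)$,
such that $\bE z^2<\infty$. Put $m(x,y)=\int z\,d\nu_{xy}$ and
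\[
S(\nu)=\frac12\iint R\big(\nu_{xy}\,\|\,\gamma_{m(x,y)}\otimes dw\big)\,dx\,dy .
\]
For $\theta<\infty$ let $\cJ(\nu)=S(\nu)+K_\theta(m)$. For $\theta=\infty$ let
$\cJ(\nu)=K_\infty(m)$ if $S(\nu)=0$, and $\cJ(\nu)=\infty$ otherwise.

We call $\xi^\ell=(\xi^\ell_1,\dots,\xi^\ell_n)$ a \emph{column}. An event is
\emph{symmetric} if it is invariant under permutations of the columns and, in the
Gaussian case, under a common rotation of the vectors $\xi_i\in\R^d$. Every event
determined by $(Z,U)$ is symmetric.

\begin{prop}\label{prop.upper}
Let $E_n$ be symmetric events with $\P(E_n)\ge e^{-(c_0+o(1))a_n}$ along a
subsequence, where $c_0<\infty$. Along a further subsequence, there are events
$E_n'\subset E_n$ of positive probability and random permutations $\pi$ such that,
conditionally on $E'_n$,
\[
(Z,U)^\pi\Rightarrow\nu,\qquad\sigma_\pi\to\sigma\ \text{ in }L^1.
\]
Here $\sigma$ is measure preserving and $\cJ(\nu)\le c_0$.
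\end{prop}

\begin{prop}\label{prop.lower}
If $\cJ(\nu)<\infty$, there are laws $\Q_n$ for $(\xi,U)$ under which
$(Z,U)\Rightarrow\nu$, and $\limsup a_n^{-1}R(\Q_n\|\P)\le\cJ(\nu)$.
\end{prop}

These propositions are proved in \S\S\ref{sec.one}--\ref{sec.lower}. The theorem
is deduced from them in \S\ref{sec.complete}.

\subsection{The partition function of one column}\label{sec.one}

For an array $A$ and a column $\xi$ with law $\mu^{\otimes n}$, put
\[
q_A=\frac1n\sum_{i<j}A_{ij}h(\xi_i,\xi_j),\qquad\Lambda_n(A)=\log\E e^{q_A},\qquad
M_n(A)_{ij}=n\,\E\big[h(\xi_i,\xi_j)e^{q_A-\Lambda_n(A)}\big],
\]
where $M_n(A)$ is given a zero diagonal. Then $\E q_A=0$,
$\E q_Aq_B=\frac12\langle A,B\rangle$, and
\begin{equation}\label{pairing}
\E\big[q_Be^{q_A-\Lambda_n(A)}\big]=\tfrac12\langle B,M_n(A)\rangle .
\end{equation}
Let $q$ be the part of $q_A$ that comes from some set of indices $r$ in the
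expansion of $h$, and let $L$ be the sum of $|\lambda_r|L_r^2$ over this set. The
Hanson--Wright inequality \cite{RV} for each $r$, combined with H\"older's
inequality, gives
\begin{equation}\label{HW}
\log\E e^{q}\le CL^2\|A\|_2^2\qquad\text{whenever }L\|A\|_\op\le c .
\end{equation}
In particular, if the arrays $B^n$ are uniformly bounded, then $q_{B^n}$ has
uniformly exponential tails. For $\eps\to0$, Taylor's formula and \eqref{pairing}
then yield
\begin{equation}\label{taylor}
\Lambda_n(\eps B^n)=\tfrac14\eps^2\|B^n\|_2^2+O(\eps^3),\qquad
\|M_n(\eps B^n)-\eps B^n\|_1=O(\eps^2).
\end{equation}

\begin{lem}\label{lem.one}
Let $A^n$ be uniformly bounded arrays with $\|A^n-A\|_\op\to0$, where
$A\in\cA^\circ$. Then
\begin{enumerate}
\item[(i)] $\limsup\Lambda_n(tA^n)<\infty$ for some $t>1$;
\item[(ii)] $\Lambda_n(A^n)=\Lambda(A)+\frac14\|A^n-A\|_2^2+o(1)$;
\item[(iii)] $\|M_n(A^n)-2\varphi'(A)-(A^n-A)\|_1\to0$.
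\end{enumerate}
\end{lem}

\begin{proof}
Let $q^*_B$ be obtained from $q_B$ by replacing all $\phi_r(\xi_i)$ with independent
standard normal variables. Arrays have trace zero, so
$\E e^{q_B^*}=e^{\Lambda(B)}$ for every array $B\in\cA^\circ$. This proves (i) in
the Gaussian case.

In the bounded case, fix $t>1$ with $t^4A\in\cA^\circ$. Choose a step kernel $A'$
close to $A$ in $\cH$, with $t^4A'\in\cA$, and then a large integer $r_0$. Let $q'$
be the part of $q_{A'}$ that comes from $r\le r_0$. By \eqref{HW} and the
Cauchy--Schwarz inequality, these choices can be made so that
$\E\exp\{\frac{t^2}{t-1}(q_{A^n}-q')\}$ is bounded for large $n$. By H\"older's
inequality, it remains to bound $\E e^{t^2q'}$.

Consider tuples $v=(v_r)_{r\le r_0}$ of functions that are constant on the cells of
$A'$. On this finite-dimensional space put
\[
|v|^2=\sum_{r\le r_0}\|v_r\|_2^2,\qquad
\mathcal Q(v)=\frac12\sum_{r\le r_0}\lambda_r\langle v_r,A'v_r\rangle .
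\]
Let $\mathbf s$ be the tuple of averages of $\phi_r(\xi_i)$ over the cells. Removing
a bounded number of vertices changes $q'$ by $O(1)$, so we may assume that the cells
contain equally many vertices. Then $q'=n\mathcal Q(\mathbf s)+O(1)$. If $r_0$ is
large, \eqref{pinsker} and \eqref{sandwich} give
\[
\mathcal Q(\bar\phi)\le t^{-3}\cR(\rho),\qquad \mathcal Q(v)\le\tfrac12t^{-4}|v|^2
\]
for all profiles $\rho$ on these cells and all $v$. By Cram\'er's theorem,
$\mathbf s$ satisfies the LDP with scaling sequence $n$ and rate function
$\inf\{\cR(\rho):\bar\phi=v\}\ge c|v|^2$. By Varadhan's lemma, the event
$\{|\mathbf s|\ge\eps\}$ contributes $o(1)$ to $\E e^{t^2q'}$ for every $\eps>0$. If
$\eps$ is small, Bernstein's inequality in finitely many directions gives
$\P(|\mathbf s|\ge x)\le Ce^{-nx^2/(2t)}$ for $x\le\eps$. The remaining contribution
is therefore at most
$C\,\E[e^{n|\mathbf s|^2/(2t^2)};|\mathbf s|<\eps]\le C$. This proves (i).

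For uniformly bounded arrays $B^n$ we have
$\E e^{iq_{B^n}}-\E e^{iq^*_{B^n}}\to0$. Indeed, the terms with $r>r_0$ have variance
$O(\sum_{r>r_0}\lambda_r^2)$. For the other terms, replace the vertices one at a
time, as in Lindeberg's method \cite{MOO}. The first two moments agree, and the
terms containing a given vertex have third absolute moment $O(n^{-3/2})$.

Since $q_B$ is linear in $B$, the pairs $(q_{A^n},q_{B^n})$ and
$(q^*_{A^n},q^*_{B^n})$ have the same subsequential limit laws. Part (i) and
\eqref{HW} give uniform integrability. Hence
\[
\Lambda_n(A^n)-\Lambda(A^n)\to0,\qquad
\big\langle B^n,\,M_n(A^n)-2\varphi'(A^n)\big\rangle\to0 .
\]
As $B^n$ is arbitrary and the diagonal cells are negligible,
$\|M_n(A^n)-2\varphi'(A^n)\|_1\to0$.

The difference $\Lambda(A^n)-\frac14\|A^n\|_2^2$ is a sum, over the eigenvalues
$\alpha$ of $A^n$, of a function of order $|\alpha|^3$. The eigenvalues with
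$|\alpha|\le\eps$ contribute $O(\eps)$, and the others converge to eigenvalues of
$A$. So this difference tends to $\Lambda(A)-\frac14\|A\|_2^2$. Since $A^n\to A$
weakly in $\cH$, (ii) follows. Finally,
\[
2\varphi'(A^n)-A^n=\sum_r\lambda_r^3\,A^n(1-\lambda_rA^n)^{-1}A^n .
\]
The $A^n$ are bounded in $\cH$ and converge in operator norm. By the inequality
$\|BB'\|_2\le\|B\|_\op\|B'\|_2$, the right side converges in $\cH$ to
$2\varphi'(A)-A$. This proves (iii).
\end{proof}

\subsection{A law of large numbers under the conditioned measure}

Fix an integer $N$ and put $d_k=\lfloor kd/N\rfloor$. Let $Z^k$ be the part of the
sum \eqref{Z} with $\ell\le d_k$. Thus $Z^0=0$ and $Z^N=Z$.

\begin{lem}\label{lem.L2}
For every $M$ there is a $C$ such that $\P(\|Z^k\|_2>C)\le e^{-Ma_n}$ for all $k$
and $n$.
\end{lem}

\begin{proof}
Put $s=a_n$. By Markov's inequality, it suffices to bound the $L^s(\P)$ norm of the
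Frobenius norm $|Z^k|_F=n\|Z^k\|_2$ by $Cn$. By the triangle inequality in $r$, we
may take $\sqrt d\,Z^k$ to be the off-diagonal part of $\Xi\Xi^T$, where
$\Xi=(\phi_r(\xi_i^\ell)/L_r)$ has independent, centered, uniformly sub-Gaussian
entries. By decoupling \cite[Theorem~3.1.1]{dlPG}, at the price of a constant factor
we may replace it with $\Xi\Xi'^T$, where $\Xi'$ is an independent copy of $\Xi$.
Given $\Xi$, the $L^s$ norm of $|\Xi\Xi'^T|_F$ is at most
$C(\sqrt n\,|\Xi|_F+\sqrt s\,|\Xi|_\op)$ by \cite[Theorem~2.1]{RV}. The $L^s$ norms
of $|\Xi|_F$ and $|\Xi|_\op$ are at most $C(\sqrt{nd}+\sqrt s)$ and
$C(\sqrt n+\sqrt d+\sqrt s)$. After division by $\sqrt d$ we get the bound
\[
C\big(n+\sqrt{ns/d}+\sqrt s+s/\sqrt d\,\big)\le Cn.\qedhere
\]
\end{proof}

Let $E_n$ be as in Proposition~\ref{prop.upper}. For large $C$, the event
$E_n\cap\{\|Z\|_2\le C\}$ has at least half the probability of $E_n$. Apply
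Lemma~\ref{lem.compact} to $(Z,U)$ conditioned on this event. We obtain $\pi$,
$\nu$, $\sigma$, and symmetric events $E_n'\subset E_n$ with
$\P(E'_n)\ge e^{-(c_0+o(1))a_n}$. Write $\P'=\P(\cdot\mid E_n')$. It remains to
prove that $\cJ(\nu)\le c_0$.

Let $(z,w)$ have law $\nu_{xy}$, let $\beta$ be an independent standard Brownian
bridge, and put
\[
Y_k=\frac kN\,z+\beta\Big(\frac kN\Big),\qquad 0\le k\le N.
\]
Denote the law of $(Y_0,\dots,Y_N,w)$ by $\tilde\nu_{xy}$. Until the end of
\S\ref{sec.upper}, $\bE$ refers to $\tilde\nu$.

\begin{lem}\label{lem.bridge}
Under $\P'$, $(Z^0,\dots,Z^N,U)^\pi\Rightarrow\tilde\nu$.
\end{lem}

\begin{proof}
The vertices $i_a=\pi(\lceil nx_a\rceil)$, $a\le4$, are uniform and independent of
$(\xi,U)$. They are distinct with probability tending to one. Put
$\mathbf y_\ell=(h(\xi^\ell_{i_a},\xi^\ell_{i_b}))_{a<b}\in\R^6$. We claim that, in
$\P'$-probability,
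\begin{equation}\label{moments}
\frac1d\sum_\ell\mathbf y_\ell\to0,\qquad
\frac1d\sum_\ell\mathbf y_\ell\mathbf y_\ell^T\to\mathrm{Id},\qquad
\max_\ell\frac{|\mathbf y_\ell|}{\sqrt d}\to0 .
\end{equation}

In the bounded case, call a quadruple of vertices bad if one of the first two
averages is more than $\eps$ away from its limit. Under $\P$ this has probability at
most $Ce^{-cd}$, and disjoint quadruples are independent. Fix $\lfloor n/4\rfloor$
disjoint quadruples. The probability that at least $\eps n$ of them are bad is at
most $2^n(Ce^{-cd})^{\eps n}$. This is $o(\P(E_n'))$, because $a_n\ll nd$. Averaging
over the choice of the quadruples gives \eqref{moments}.

In the Gaussian case, let $\Xi$ be the $4\times d$ matrix with rows $\xi_{i_a}$. The
same argument shows that $\Sigma=\Xi\Xi^T/d\to\mathrm{Id}$. By rotation invariance,
$\Xi$ is distributed as $\Sigma^{1/2}(\Xi'\Xi'^T/d)^{-1/2}\Xi'$, where $\Xi'$ is an
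independent standard Gaussian matrix. The $4\times4$ factor in front of $\Xi'$ tends
to the identity, and \eqref{moments} follows again.

Now condition on the points $x_a$, on $U$, and on the unordered collection of
columns. These data determine $Z$, $\pi$, and the occurrence of $E_n'$. So under
$\P'$ the order of the columns is still uniformly random. We apply Hoeffding's
combinatorial central limit theorem \cite{Hoe} and the Cram\'er--Wold device. By
\eqref{moments}, the conditional law of
\[
\Big(d^{-1/2}\sum_{\ell\le d_k}\mathbf y_\ell-\frac{d_k}d\,d^{-1/2}\sum_{\ell\le d}\mathbf y_\ell\Big)_{k\le N}
\]
converges in probability to that of six independent Brownian bridges at the times
$k/N$. Together with $(Z,U)^\pi\Rightarrow\nu$, this proves the lemma.
\end{proof}

Let $\nu'_{xy}$ be the law of $z$ under $\nu_{xy}$. By the chain rule,
$S(\nu)=S_1+S_2$, where
\[
S_1=\frac12\iint R(\nu'_{xy}\|\gamma_{m(x,y)}),\qquad
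S_2=\frac12\iint R(\nu_{xy}\|\nu'_{xy}\otimes dw).
\]
Define the centered drift of the bridges and its energy by
\[
b_k=N\,\bE[Y_{k+1}-Y_k\mid x,y,Y_k]-m(x,y),\qquad
\mathcal E_N=\frac1{4N}\sum_{k<N}\bE\,b_k^2 .
\]
Each $b_k$ is square integrable and symmetric in $x,y$, and $\bE[b_k\mid x,y]=0$.

\begin{lem}\label{lem.follmer}
$\liminf_{N\to\infty}\mathcal E_N\ge S_1$.
\end{lem}

\begin{proof}
By Fatou's lemma we may fix $(x,y)$, and after a translation we may assume $m=0$.
In the filtration generated by $z$ and $\beta$, the process $Y(s)=sz+\beta(s)$ is a
Brownian motion plus a drift of integrable total variation. For
$\Psi\in C_c^\infty(\R)$ put $\psi(s,\eta)=\log\E e^{\Psi(\eta+\sqrt{1-s}\,G)}$.
This function has bounded derivatives and solves
$\psi_s+\frac12\psi_{\eta\eta}+\frac12\psi_\eta^2=0$. It\^o's formula and the
$L^1$ convergence of Riemann sums give
\[
\E\Psi(z)-\log\E e^{\Psi(G)}=\lim_{N\to\infty}\frac1N\sum_{k<N}
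\E\Big[\psi_\eta(\tfrac kN,Y_k)\,b_k-\tfrac12\psi_\eta(\tfrac kN,Y_k)^2\Big]
\le\liminf_{N\to\infty}\frac1{2N}\sum_{k<N}\E b_k^2 .
\]
By the Donsker--Varadhan formula, the supremum of the left side over $\Psi$ is
$R(\nu'_{xy}\|\gamma_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.upper}}\label{sec.upper}

Let $\psi_k(x,y,z)$, $k<N$, and $\chi(x,y,z,w)$ be bounded functions that are
symmetric step functions of $(x,y)$ and are continuous in the other variables.
Assume that $\int e^{\chi}dw\equiv1$. For now let $\theta>0$, and assume also that
\[
\bar\psi_k(x,y):=\bE[\psi_k(x,y,Y_k)\mid x,y]\in\cA^\circ .
\]
Take a dyadic partition into $J$ intervals that serves all these functions. For
every map $\mathbf c$ that assigns one of the intervals to each vertex, put
$A^k_{ij}=\psi_k(\mathbf c_i,\mathbf c_j,Z^k_{ij})$ for $i\ne j$, and
\[
\mathcal L_{\mathbf c}=\sum_{k<N}\ \sum_{d_k<\ell\le d_{k+1}}
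\big[q_{A^k}(\xi^\ell)-\Lambda_n(A^k)\big]
+\sum_{i<j}\chi(\mathbf c_i,\mathbf c_j,Z_{ij},U_{ij}).
\]
The array $A^k$ depends only on the first $d_k$ columns. Integrating first over $U$
and then over the columns in reverse order gives $\E e^{\mathcal L_{\mathbf c}}\le1$.
Therefore
\begin{equation}\label{union}
\P\big(\max_{\mathbf c}\mathcal L_{\mathbf c}\ge s\big)\le J^ne^{-s},
\qquad J^n=e^{o(a_n)}.
\end{equation}

On $E_n'$, assign to the vertex $\pi(i)$ the interval that contains $i/n$. The sum of
$q_{A^k}(\xi^\ell)$ over the $k$th group of columns equals
$\frac12n\sqrt d\,\langle A^k,Z^{k+1}-Z^k\rangle$. By Lemmas~\ref{lem.op} and
\ref{lem.bridge}, in $\P'$-probability,
\[
\|(A^k)^\pi-\bar\psi_k\|_\op\to0,\qquad\|A^k\|_2^2\to\bE\psi_k^2,\qquad
\langle A^k,Z^{k+1}-Z^k\rangle\to\bE[\psi_k\,(Y_{k+1}-Y_k)].
\]
For the last limit we truncate the increment. The truncation error is uniformly
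small, because by Lemma~\ref{lem.L2} the increments are bounded in $\cH$ with
$\P'$-probability tending to one. The function $\Lambda_n$ is invariant under
relabeling, so Lemma~\ref{lem.one}(ii) applies. In $\P'$-probability we get
\begin{equation}\label{L}
\mathcal L_{\mathbf c}=n\sqrt d\,\big(\mathsf a+o(1)\big)-d\,\big(\mathsf b+o(1)\big)
+n^2\big(\tfrac12\bE\chi+o(1)\big),
\end{equation}
where the last term is absent if $\chi=0$, and
\[
\mathsf a=\frac12\sum_{k<N}\bE[\psi_k\,(Y_{k+1}-Y_k)],\qquad
\mathsf b=\frac1N\sum_{k<N}\Big[\Lambda(\bar\psi_k)+\frac14\bE(\psi_k-\bar\psi_k)^2\Big].
\]
By \eqref{union}, the limit of $\mathcal L_{\mathbf c}/a_n$ is at most $c_0$.

We now optimize the test functions. The admissible $\psi_k$ are dense in $L^2$
among symmetric functions of $(x,y,Y_k)$ with $\bar\psi_k\in\cA^\circ$, and
$\mathsf a$ and $\mathsf b$ are continuous on that set. In the resulting inequality
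we may therefore take $\psi_k=A+sb_k$ with any $A\in\cA^\circ$ and $s\ge0$. This gives
\[
\mathsf a=\tfrac12\langle A,m\rangle+2s\,\mathcal E_N,\qquad
\mathsf b=\Lambda(A)+s^2\mathcal E_N .
\]
Also, the supremum of $\frac12\bE\chi$ is $S_2$. To see this, take a test function
$\chi_0$ in the Donsker--Varadhan formula, put
$\chi=\chi_0-\log\int e^{\chi_0}dw$, and use Jensen's inequality.

\emph{The case $0<\theta<\infty$.} By \eqref{L},
$c_0\ge\mathsf a/\theta-\mathsf b/\theta^2+\frac12\bE\chi$. With $s=\theta$ we obtain
\[
c_0\ge\frac{\langle A,m\rangle}{2\theta}-\frac{\Lambda(A)}{\theta^2}+\mathcal E_N+S_2 .
\]
Take the supremum over $A$, let $N\to\infty$, and use Lemma~\ref{lem.follmer}.

\emph{The case $\theta=\infty$.} Here $d\ll a_n\ll n^2$. Taking $\psi_k=0$ gives
$\bE\chi\le0$ for all $\chi$, so $S_2=0$. Taking $\chi=0$ gives
$c_0\ge\frac12\langle A,m\rangle+2s\,\mathcal E_N$ for all $A$ and $s$. Hence
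$K_\infty(m)\le c_0$, and $\mathcal E_N=0$ for every $N$. By
Lemma~\ref{lem.follmer}, $S_1=0$.

\emph{The case $\theta=0$.} Replace $A^k$ by $\theta_nA^k$, and use \eqref{taylor} in
place of Lemma~\ref{lem.one}. No condition on $\bar\psi_k$ is needed, and we obtain
\[
c_0\ge\mathsf a-\frac1{4N}\sum_{k<N}\bE\psi_k^2+\frac12\bE\chi .
\]
The choice $\psi_k=m+b_k$ gives $c_0\ge\frac14\|m\|_2^2+\mathcal E_N+S_2$, and we
let $N\to\infty$.

In all three cases $\cJ(\nu)\le c_0$. \qed

\subsection{Proof of Proposition~\ref{prop.lower}}\label{sec.lower}

Call $\nu$ \emph{attainable at cost $c_0$} if there are laws $\Q_n$ under which
$(Z,U)\Rightarrow\nu$ and $\limsup a_n^{-1}R(\Q_n\|\P)\le c_0$. Suppose that $\nu^j$
is attainable at cost $c_j$ and that $\nu^j_{xy}\to\nu_{xy}$ weakly for a.e.\
$(x,y)$. Then the limit laws in \eqref{four} converge, and a diagonal argument shows
that $\nu$ is attainable at cost $\limsup c_j$. We may therefore work with
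approximations.

\medskip\noindent\emph{Step 1: approximation of the mean.}
We define \emph{simple} kernels $m$ and their \emph{prices} $\mathsf k$. Below,
$\rho^j$ are finitely many profiles and $c_j\ge0$.
\begin{itemize}
\item If $\theta=0$, then $m$ is any step kernel and $\mathsf k=\frac14\|m\|_2^2$.
\item If $\theta=\infty$, then $m=\sum_jc_jm_{\rho^j}$ and
$\mathsf k=\sum_jc_j\cR(\rho^j)$.
\item If $0<\theta<\infty$, then for some step kernel $A\in\cA^\circ$,
\[
m=\frac2\theta\varphi'(A)+\sum_jc_jm_{\rho^j},\qquad
\mathsf k=\frac{\langle A,\varphi'(A)\rangle-\Lambda(A)}{\theta^2}
+\frac1\theta\sum_jc_j\cR(\rho^j).
\]
\end{itemize}
All simple kernels are step kernels. We claim that every $m$ with
$K_\theta(m)<\infty$ is a limit in $\cH$ of simple kernels whose prices have upper
limit at most $K_\theta(m)$.

For $\theta=0$ this is clear. For $\theta=\infty$, the infimum of the prices of a
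kernel is a convex, positively homogeneous function of the kernel. Its convex
conjugate is zero on $\cA$ and infinite elsewhere. By the Fenchel--Moreau theorem,
its lower semicontinuous envelope is $K_\infty$, which is the claim.

For $0<\theta<\infty$, fix $t\in(0,1)$ and maximize
$\frac t{2\theta}\langle A,m\rangle-\theta^{-2}\Lambda(A)$ over $A\in t\cA$. This
function is concave, continuous, and at most
$tK_\theta(m)-(1-t)\theta^{-2}\Lambda(A)$. So it has a maximizer $A$. Put
$m'=tm-\frac2\theta\varphi'(A)$. The first order condition says that $A$ maximizes
$\langle\cdot,m'\rangle$ over $t\cA$. Thus
$\frac12\langle A,m'\rangle=tK_\infty(m')$, and the maximal value is
\[
\frac{\langle A,\varphi'(A)\rangle-\Lambda(A)}{\theta^2}+\frac t\theta K_\infty(m')
\le tK_\theta(m).
\]
The first term is nonnegative by convexity. So the inequality remains true when
both factors $t$ are removed. Now approximate $A$ by step kernels, approximate $m'$
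as in the case $\theta=\infty$, and let $t\to1$. The claim follows.

\medskip\noindent\emph{Step 2: one group of columns.}
Let $m$ be simple with price $\mathsf k$. Let $B^n$ be uniformly bounded arrays with
$\|B^n\|_\op\to0$, and let $B^n=0$ if $\theta=\infty$. We construct a law for a group
of $d/N+O(1)$ columns with two properties.
\begin{enumerate}
\item[(a)] Its relative entropy is
$\frac{a_n}N\big(\mathsf k+\frac14\|B^n\|_2^2+o(1)\big)$.
\item[(b)] Let $\Delta$ be the contribution of the group to $Z$. For all but
$o(n^4)$ quadruples of vertices, the joint law of the six corresponding entries of
$\Delta-(m+B^n)/N$ is within $o(1)$ of $N(0,\mathrm{Id}/N)$ in the Prokhorov metric.
\end{enumerate}

The columns are chosen independently. For each profile $\rho^j$, give
$\lfloor c_j\sqrt d/N\rfloor$ columns the product law $\bigotimes_i\rho^j_{i/n}$.
They add $c_jm_{\rho^j}/N+o(1)$ to the mean of $\Delta$ and $O(d^{-1/2})$ to the
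variance of each entry. Their relative entropy is
$n\sqrt d\,(c_j\cR(\rho^j)/N+o(1))$.

Give each of the other $(1+o(1))d/N$ columns the density
$e^{q_{A^n}-\Lambda_n(A^n)}$, where
\[
A^n=\theta_n(m+B^n)\ \ (\theta=0),\qquad A^n=A+\theta B^n\ \ (0<\theta<\infty),
\qquad A^n=0\ \ (\theta=\infty).
\]
Together they add $(1+o(1))M_n(A^n)/(N\theta_n)$ to the mean of $\Delta$. By
\eqref{pairing}, each has relative entropy
$\frac12\langle A^n,M_n(A^n)\rangle-\Lambda_n(A^n)$. For $0<\theta<\infty$,
Lemma~\ref{lem.one} shows that this entropy is
\[
\langle A,\varphi'(A)\rangle-\Lambda(A)+\tfrac14\theta^2\|B^n\|_2^2+o(1),
\]
and that $M_n(A^n)/\theta_n=\frac2\theta\varphi'(A)+B^n+o(1)$ in $L^1$. For
$\theta=0$, \eqref{taylor} gives the values
$\frac14\theta_n^2(\|m\|_2^2+\|B^n\|_2^2+o(1))$ and $m+B^n+o(1)$. This proves (a),
and it shows that the mean of $\Delta$ is $(m+B^n)/N+o(1)$ in $L^1$.

One tilted column has bounded relative entropy. Relative entropy with respect to a
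product measure is superadditive over disjoint quadruples. So, by Pinsker's
inequality, the marginal of the column on all but $o(n^4)$ quadruples is within
$o(1)$ of $\mu^{\otimes4}$ in total variation. All moments of $h(\xi_i,\xi_j)$ stay
bounded, by Lemma~\ref{lem.one}(i) and H\"older's inequality. Hence the covariance
matrix of the six variables $h(\xi_i,\xi_j)$ tends to the identity. Lyapunov's
central limit theorem gives (b).

The sequence $B^n$ was arbitrary. So for every $\eps_n\to0$, the errors in (a) and
(b) are uniform over arrays with $\|B\|_\infty\le C$ and $\|B\|_\op\le\eps_n$.

If $\theta=\infty$, take $N=1$ and leave $U$ unchanged. Together with Step~1, this
proves the proposition in that case.

\medskip\noindent\emph{Step 3: the case $\theta<\infty$.}
Let $\nu^0_{xy}$ be the law of $(z-m(x,y),w)$ under $\nu_{xy}$. Averaging $\nu^0$
over dyadic squares does not increase its mean relative entropy with respect to
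$\gamma_0\otimes dw$, and the averages converge weakly to $\nu^0_{xy}$ a.e. Next
truncate, smooth, and normalize the densities of these finitely many measures. We
obtain smooth positive densities $\omega_{xy}(z,w)$ with respect to
$\gamma_0\otimes dw$, constant for large $|z|$, that approximate them in total
variation and in entropy. The entropies are bounded, so the means in $z$ tend to
zero along this approximation. By Step~1, it now suffices to prove the following.
Let $m$ be simple with price $\mathsf k$, and let $(\eta,w)$ have density
$\omega_{xy}$. Then the law of $(\eta-\E\eta+m(x,y),w)$ is attainable at cost
\begin{equation}\label{target}
\mathsf k+\frac12\iint\Big(\int\omega_{xy}\log\omega_{xy}\,d\gamma_0\,dw\Big)dx\,dy .
\end{equation}

We suppress $(x,y)$. Put $\bar\omega(z)=\int\omega(z,w)\,dw$. F\"ollmer's drift
\[
b(s,\eta)=\partial_\eta\log\E\,\bar\omega(\eta+\sqrt{1-s}\,G)
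\]
is bounded and Lipschitz. Let $\eta(s)$ be the diffusion started at $0$ with this
drift and unit noise. Then $\eta(1)$ has law $\bar\omega\gamma_0$, and
\cite{Fol,Leh}
\begin{equation}\label{energy}
\frac12\,\E\int_0^1b(s,\eta(s))^2ds=R(\bar\omega\gamma_0\|\gamma_0).
\end{equation}
With independent standard normal $G_k$, consider the Euler scheme
\[
\eta_0=0,\qquad\eta_{k+1}=\eta_k+\frac{b(k/N,\eta_k)}N+\frac{G_k}{\sqrt N},
\]
and put $e_k=km/N-\E\eta_k$.

We generate the $N$ groups of columns in turn. Given the first $k$ groups, apply
Step~2 with the array
\[
B^k=b(k/N,Z^k-e_k)-\E\,b(k/N,\eta_k).
\]
Suppose that $Z^k$ converges, in the sense of \eqref{four}, to the law of
$\eta_k+e_k$. By Lemma~\ref{lem.op}, in probability,
\[
\|B^k\|_\op\to0,\qquad\|B^k\|_2^2\to\iint\operatorname{Var}b(k/N,\eta_k).
\]
Choose $\eps_n\to0$ so slowly that the probability of $\|B^k\|_\op>\eps_n$ tends to
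zero. On this exceptional event, use the zero array in place of $B^k$. By (b),
$Z^{k+1}$ converges to the law of $\eta_{k+1}+e_{k+1}$, which completes the
induction. Finally, given the columns, choose the $U_{ij}$ independently with
densities $(\omega/\bar\omega)(Z_{ij}-e_N,\cdot)$.

By the chain rule for relative entropy, property (a), and Lemma~\ref{lem.op}, the
cost of this construction is at most
\[
\mathsf k+\iint\Big[\frac1{4N}\sum_{k<N}\E\,b(k/N,\eta_k)^2
+\frac12\,\E\int\Big(\frac{\omega}{\bar\omega}\log\frac{\omega}{\bar\omega}\Big)(\eta_N,w)\,dw\Big]dx\,dy .
\]
As $N\to\infty$, the Euler scheme converges in law to the diffusion. By
\eqref{energy}, the cost tends to \eqref{target}. \qed

\subsection{Completion of the proof of Theorem~\ref{thm.main}}\label{sec.complete}

Put $V_{\nu,\sigma}(x,y)=\nu_{xy}\{w\le W(\sigma(x),\sigma(y),z)\}$. We first check that
\begin{equation}\label{contract}
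\Upsilon_\theta(V,\sigma)=\inf\{\cJ(\nu):V_{\nu,\sigma}=V\}.
\end{equation}
For $\theta=\infty$ this is the definition. For $\theta=0$ we have
$\cJ(\nu)=\frac12\iint R(\nu_{xy}\|\gamma_0\otimes dw)$, and the least relative
entropy with a given probability of one event is the Bernoulli relative entropy.
For $0<\theta<\infty$ we use the duality between relative entropy and the
logarithmic moment generating function \cite[Lemma~6.2.3]{DE}. It says that $\kappa$
is the least relative entropy with respect to $\gamma_m\otimes dw$ among laws with
mean $m$ and edge probability $v$. In both cases, near minimizers can be selected
measurably in $(x,y)$. Finite entropy implies that $\bE z^2<\infty$.

If $\cJ(\nu)<\infty$ and $\sigma$ is measure preserving, the law of
$(\sigma(x),\sigma(y),z,w)$ is absolutely continuous. So Lemma~\ref{lem.op} applies
to the function $\1\{w\le W\}$. It shows that, in probability,
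\begin{equation}\label{graphlimit}
(Z,U)^\pi\Rightarrow\nu\ \text{ and }\ \sigma_\pi\to\sigma
\qquad\text{imply}\qquad
\delta\big(\hat H^n,(V_{\nu,\sigma},\sigma)\big)\to0 .
\end{equation}

Let $\mathcal C$ be closed and $E_n=\{\hat H^n\in\mathcal C\}$. Suppose that
$c_0=\liminf(-a_n^{-1}\log\P(E_n))$ is finite. By Proposition~\ref{prop.upper},
\eqref{graphlimit}, and \eqref{contract}, the set $\mathcal C$ contains a point at
which $I_\theta\le c_0$. This is the upper bound.

Let $\mathcal O$ be an open set that contains the class of
$(V_{\nu,\sigma},\sigma)$, where $\cJ(\nu)<\infty$. Let $\pi(i)$ be the rank of the
average of $\sigma$ over $((i-1)/n,i/n]$ among these $n$ averages. Since $\sigma$ is
measure preserving, $\sigma_\pi\to\sigma$ in $L^1$. The law of $(\xi,U)$ is invariant
under relabeling. So Proposition~\ref{prop.lower} provides laws $\Q_n$, with the
same entropy bound, under which $(Z,U)^\pi\Rightarrow\nu$. By \eqref{graphlimit},
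$\Q_n(\hat H^n\in\mathcal O)\to1$. The entropy inequality
\[
-\log\P(\hat H^n\in\mathcal O)\le\frac{R(\Q_n\|\P)+\log2}{\Q_n(\hat H^n\in\mathcal O)}
\]
and \eqref{contract} give the lower bound. Compactness of the level sets is proved
in the appendix. \qed

\section{Applying the contraction principle}\label{sec.contract}

\begin{proof}[Proof of Lemma~\ref{lem.cont}]
The map $F$ commutes with rearrangements. It therefore suffices to show that
$\|V_j-V\|_\square+\|\sigma_j-\sigma\|_1\to0$ implies that $u_j=F(V_j,\sigma_j)$
converges to $u=F(V,\sigma)$ in $\cY$. Put
\[
\eps_j(t)=\int\Big|\int(V_j-V)(x,y)\,D(u(t,x),u(t,y))\,dy\Big|\,dx .
\]
Fix $t$. If $D(u(t,x),u(t,y))$ is replaced by a step function, the expression tends
to zero by convergence in cut norm. The replacement changes it by at most the $L^1$
error of the approximation. So $\eps_j(t)\to0$, and the $\eps_j$ are uniformly
bounded. Gronwall's inequality gives
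\[
\sup_{t\le T}\|u_j(t)-u(t)\|_1\le C\Big(\|g\circ\sigma_j-g\circ\sigma\|_1
+\int_0^T\eps_j(t)\,dt\Big)\to0 .
\]
The solutions are uniformly bounded, so they also converge in $\cY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.dyn}]
By the contraction principle, $F(\hat H^n)$ satisfies the stated LDP. The functions
$u^n$ and $F(X,\mathrm{id})$ solve the same equation, and their initial data differ
by a deterministic $o(1)$ in the supremum norm. By Gronwall's inequality, their
distance is bounded by a deterministic $o(1)$. So they satisfy the same LDP.
\end{proof}

\section{Extensions and consequences}\label{sec.ext}

\subsection{The sphere}

\begin{thm}\label{thm.sphere}
Let $\mathbf v_1,\dots,\mathbf v_n$ be independent uniform points on the unit sphere
of $\R^d$. Replace $Z_{ij}$ in \eqref{X} by
$\tilde Z_{ij}=\sqrt d\,\langle\mathbf v_i,\mathbf v_j\rangle$. Then
Theorems~\ref{thm.main} and \ref{thm.dyn} hold with the rate functions of the
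Gaussian case.
\end{thm}

\begin{proof}
Take $\mathbf v_i=\xi_i/|\xi_i|$ with Gaussian $\xi_i$. Then
$\tilde Z_{ij}=s_is_jZ_{ij}$, where $s_i=\sqrt d/|\xi_i|$. The event that
$|s_i-1|>\eps$ for at least $\eps n$ vertices has probability at most $e^{-cnd}$ for
large $n$. By the entropy inequality, its probability tends to zero under any
sequence of laws with relative entropy $O(a_n)$. Hence
Propositions~\ref{prop.upper} and \ref{prop.lower} hold with $\tilde Z$ in place of
$Z$. Events determined by $(\tilde Z,U)$ are symmetric, so the rest of the proof is
unchanged.
\end{proof}

\subsection{Threshold graphs}

In this subsection $W=\1\{z\ge-z_p\}$, so that $\bar W(m)=\Phi(z_p+m)$. The rate
function $I_0$ is that of Chatterjee and Varadhan. The first corollary identifies
the dimension at which the edges become independent on the exponential scale. It
also gives the accuracy of the continuum limit in every dimension.

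\begin{cor}\label{cor.threshold}
The following holds on the sphere and in every geometry of Assumption~\ref{as.h}.
\begin{enumerate}
\item[(i)] The threshold graph satisfies the LDP with scaling sequence $n^2$ and rate
function $I_0$ if and only if $d/n^2\to\infty$.
\item[(ii)] Let $\mathcal O\subset\hat\cY$ be an open set that contains a solution of
\eqref{cKM} for some $(V,\sigma)$. Suppose that its closure does not contain the
solution for $V\equiv p$. Then
\[
-\log\P(\hat u^n\in\mathcal O)\asymp n\min(n,\sqrt d).
\]
\end{enumerate}
\end{cor}

\begin{proof}
We first show that $I_\theta$ is finite on a dense set. Let $V$ be a step graphon
with values in $(0,1)$, written on a fine partition. Add $M\lambda_1$ to
$\Phi^{-1}(V)-z_p$ on the diagonal cells, and call the result $m$. For large $M$,
the kernel $m/\lambda_1$ is a finite sum of kernels $v\otimes v$. By \eqref{small},
$K_\infty(m)<\infty$, and hence $K_\theta(m)<\infty$ for every $\theta$. The graphon
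$\Phi(z_p+m)$ has cost at most $K_\theta(m)$, for any $\sigma$, and it agrees with
$V$ off the diagonal cells. This proves density.

The infimum of $\cJ$ that defines $I_\theta$ is attained (see the appendix), and
$K_\theta(m)>0$ for $m\ne0$. So $V\equiv p$ is the only zero of $I_\theta$. Part (ii)
now follows from Theorem~\ref{thm.dyn} and the compactness of $\hat\cX$.

If $\theta=\infty$, density shows that every nonempty open set has probability
$e^{-o(n^2)}$. This rules out the LDP in (i). Let $0<\theta<\infty$. For $q\ne p$,
the value $I_0(q)$ at the constant graphon is attained by a constant $\nu$. Its mean
$s$ has the sign of $q-p$, and $s\to0$ as $q\to p$. By Jensen's inequality,
$\Lambda(A)\ge\varphi(\iint A)$. Therefore
\[
K_\theta(s)\le\sup_\alpha\Big\{\frac{\alpha s}{2\theta}-\frac{\varphi(\alpha)}{\theta^2}\Big\},
\qquad
\varphi(\alpha)=\frac{\alpha^2}4+\frac{\alpha^3}6\sum_r\lambda_r^3
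+\frac{\alpha^4}8\sum_r\lambda_r^4+O(|\alpha|^5).
\]
Choose $q$ close to $p$ with $s\sum_r\lambda_r^3\ge0$. The maximizer $\alpha$ is small
and has the sign of $s$, so $\varphi(\alpha)>\alpha^2/4$. Hence
$K_\theta(s)<s^2/4=K_0(s)$, and $I_\theta(q)<I_0(q)$. Rate functions are unique, and
(i) follows.
\end{proof}

When $h$ is positive semidefinite, put
\[
\tau=\sup\Big\{\frac{\iint h\,d\rho\,d\rho}{2R(\rho\|\mu)}:\ 0<R(\rho\|\mu)<\infty\Big\}.
\]
For $h(\xi,\xi')=\xi\xi'$, the Donsker--Varadhan formula shows that $\tau$ is the
least constant with $\E e^{t\xi}\le e^{\tau t^2/2}$ for all $t$. So $\tau=1$ for
Gaussian and $\pm1$ features, while $\tau>1$ if $\E\xi^3\ne0$. The sphere has the
rate functions of the Gaussian case, and for it we put $\tau=1$.

\begin{cor}\label{cor.explicit}
\begin{enumerate}
\item[(i)] On the sphere, and for inner products with $\tau=1$,
\[
K_\theta(m)=\frac1{2\theta^2}\tr\big[\theta m-\log(1+\theta m)\big]\quad(0<\theta<\infty),
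\qquad K_\infty(m)=\frac12\tr m .
\]
The first expression is read as $+\infty$ unless $1+\theta m\succ0$, and the second
unless $m\succeq0$.
\item[(ii)] Let $h$ be positive semidefinite, $1\ll d\ll n^2$, and
$\frac12\le p<q<1$. Then
\[
\lim_{n\to\infty}\frac1{n\sqrt d}\log\P\Big(\frac1{n^2}\sum_{i,j}X_{ij}\ge q\Big)
=-\frac{\Phi^{-1}(q)-\Phi^{-1}(p)}{2\tau}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
If $h$ is positive semidefinite and $A\preceq1/\tau$, then
\[
\langle A,m_\rho\rangle\le\tau^{-1}\sum_r\lambda_r\|\bar\phi_r\|_2^2\le2\cR(\rho),
\]
so $A\in\cA$. In case (i), this and \eqref{sandwich} give $\cA=\{A\preceq1\}$. By
Jensen's inequality, the suprema in \eqref{K} may be restricted to operators that
are diagonal in an eigenbasis of $m$. Optimizing each diagonal entry proves (i).

In case (ii), the same inclusion shows that $K_\infty(m)<\infty$ implies
$m\succeq0$ and $K_\infty(m)\ge\tr m/(2\tau)$. The spectral expansion of such an $m$
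gives $m(x,y)\le v(x)v(y)$, with $v\ge0$ and $\|v\|_2^2=\tr m$. The function $\Phi$
is concave on $[z_p,\infty)$, because $z_p\ge0$. Hence
\[
\iint\Phi(z_p+m)\le\Phi\big(z_p+\|v\|_1^2\big)\le\Phi(z_p+\tr m).
\]
So an edge density of at least $q$ costs at least $(z_q-z_p)/(2\tau)$. Conversely,
constant profiles show that $K_\infty(s)\le s/(2\tau)$ for every constant $s>0$.
Apply the lower bound of the LDP with $s\downarrow z_q-z_p$.
\end{proof}

Part (i) gives the exponents stated in the introduction. Part (ii) shows that the
rate depends on the law of the features, and not only on the spectrum of $h$.

\begin{rem}
In case (i), $K_\theta(m)=\frac14\tr m^2-\frac\theta6\tr m^3+O(\theta^2)$ for fixed
$m$. The cubic term matches the signed triangle correction found in
\cite{MSX,HMS2}. The determinant sums the corrections from cycles of all lengths.
\end{rem}

\begin{rem}
All results above concern dense graphs, since $W$ does not depend on $n$. Sparse
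geometric graphs, in which the threshold grows with $n$, are not covered.
\end{rem}

\section{Appendix: Lower semicontinuity of $I_\theta$}

Let $\hat V_j\to\hat V$ and $\limsup I_\theta(\hat V_j)\le c_0<\infty$. By the lower
bound, every ball around $\hat V$ has probability at least $e^{-(c_0+o(1))a_n}$. The
same is then true of the events
$E_n=\{\delta(\hat H^n,\hat V)\le\eps_n\}$, provided that $\eps_n\to0$ slowly enough.
Proposition~\ref{prop.upper} and \eqref{graphlimit} give $\nu$ and $\sigma$ with
$(V_{\nu,\sigma},\sigma)\in\hat V$ and $\cJ(\nu)\le c_0$. By \eqref{contract},
$I_\theta(\hat V)\le c_0$. So the level sets of $I_\theta$ are closed in the compact
space $\hat\cX$. The choice $\hat V_j=\hat V$ shows in addition that every finite
value $I_\theta(\hat V)$ is attained by some pair $(\nu,\sigma)$. \qed

\end{document}
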